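\documentclass[twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nb}{\bar{\mathbf{n}}}
\title{\bf Subconvexity for the Koecher--Maass series\\ of Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a Siegel cusp form of degree $n$ and even weight for the full modular group.
The convexity bound for its Koecher--Maass series on the critical line has exponent
$n(n+1)/4$. We lower this exponent by one tenth in every degree. In degree two we lower it
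by one third, from $3/2$ to $1$, and we prove a mean square estimate of the same strength.
\end{abstract}

\section{Introduction}

Subconvexity is mostly studied for Euler products, but the problem makes sense for any
Dirichlet series with a functional equation. In the absence of an Euler product it has been
solved for Epstein zeta functions [Bl] and for Shintani's zeta function [HL], among others.
Here we solve it for the Koecher--Maass series of Siegel cusp forms. These series are the
Mellin transforms of the forms. Together with their twists they underlie the converse theorem
of [Im], and in degree two their coefficients are the periods in B\"ocherer's conjecture, see [FM].

Let
$$
F(Z)=\sum_{Q>0}a(Q)e(\tr QZ)
$$
be a nonzero cusp form of even weight $k$ for $Sp(n,\Z)$. Here $e(z)=e^{2\pi iz}$, and $Q$ runs
over the positive definite half-integral matrices of size $n$. The Koecher--Maass series of $F$ is
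\begin{equation}
K_F(s)=\sum_{\{Q\}}\frac{a(Q)}{w(Q)(\det Q)^s},
\end{equation}
where the sum is over $GL(n,\Z)$-classes and $w(Q)$ is the number of automorphs of $Q$.
It converges absolutely for $\Re s>\frac k2+\frac{n+1}4$, extends to an entire function, and has a
functional equation under $s\to k-s$; see Section 3. The Phragm\'en--Lindel\"of principle gives
the convexity bound
\begin{equation}\label{convex}
K_F\left(\tfrac k2+it\right)\ll_{F,\varepsilon}(1+|t|)^{\frac{n(n+1)}4+\varepsilon}.
\end{equation}
For $n=1$, Good [Go] replaced the exponent $\frac12$ by $\frac13$. For $n\geqslant2$ we know of no
earlier improvement of \eqref{convex} which applies to a general cusp form. We prove two theorems.

\begin{theorem}\label{T1}
For every $n\geqslant1$, every cusp form $F$ as above and all real $t$,
\begin{equation}
K_F\left(\tfrac k2+it\right)\ll_F(1+|t|)^{\frac{9n(n+1)}{40}}.
\end{equation}
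\end{theorem}

\begin{theorem}\label{T2}
Let $n=2$ and $\varepsilon>0$. For all real $t$ and all $T\geqslant1$,
\begin{equation}
K_F\left(\tfrac k2+it\right)\ll_{F,\varepsilon}(1+|t|)^{1+\varepsilon},\qquad
\int_{-T}^{T}\left|K_F\left(\tfrac k2+it\right)\right|^2dt\ll_{F,\varepsilon}T^{2+\varepsilon}.
\end{equation}
\end{theorem}

The mean square estimate yields cancellation in sums of Fourier coefficients.

\begin{corollary}\label{C1}
For $n=2$ and $X\geqslant1$,
$$
\sum_{\{Q\},\ \det Q\leqslant X}\frac{a(Q)}{w(Q)(\det Q)^{k/2}}\ll_{F,\varepsilon}X^{\frac38+\varepsilon}.
$$
\end{corollary}

\noindent{\bf Remarks.} 1. Like Good's theorem, Theorem \ref{T2} is of Weyl strength: its exponent is
two thirds of the convexity exponent. For $n\geqslant3$ we do not reach the corresponding exponent
$n(n+1)/6$. We lose in Lemma \ref{sublevel}, where pairs of eigenvalues of opposite signs are
discarded, and again in the cusps.

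2. In degree two, convexity would give the exponent $1$ if the sum of $a(Q)$ over the classes of
a fixed determinant had square root cancellation. This fails for Saito--Kurokawa lifts, whose
coefficients are constant on the primitive classes of a given determinant. Theorem \ref{T2}
holds for these forms as well.

3. We do not assume that $F$ is a Hecke eigenform. For lifts from $GL(2)$ there are explicit
formulas for $K_F$, see [IK], but they play no role here.

\medskip
For Theorem \ref{T1} we write $K_F$ as a period over $GL(n)$. We choose a test vector which
allows us to thicken the orbit, apply Cauchy's inequality on $Sp(n,\Z)\backslash Sp(n,\R)$, and
estimate the resulting sum over the modular group. Bounding periods through test vectors goes back to
Bernstein and Reznikov [BR] and Venkatesh [Ve]. The reduction to a volume estimate is in the
spirit of Nelson [Ne], and for $n=1$ it corresponds to the spacing problem in Jutila's method [Ju].
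The estimate needed here is Proposition \ref{count}.
For Theorem \ref{T2} we unfold the period by Poisson summation and apply the inversion formula to each
Fourier--Jacobi coefficient. Only one of its theta components survives, and we show that this
component is small in mean square.

\section{A review of Siegel modular forms}

General references are [Fr], [Kl] and [Ma]. Let $\mathcal S$ be the space of real symmetric
matrices of size $n$, let $\mathcal P$ be the cone of positive definite ones, and put
$$
d=\dim\mathcal S=\frac{n(n+1)}2.
$$
We write $\|\cdot\|$ for the operator norm, $|E|$ for the Lebesgue measure of $E\subset\mathcal S$, and
we identify scalars with scalar matrices. Implied constants may depend on $F$, on $\varepsilon$, and on
auxiliary data which have been fixed. The letter $c$ denotes a positive constant of this kind, not
always the same.

The group $G=Sp(n,\R)$ acts on $\mathbb H_n=\mathcal S+i\mathcal P$, and we put $\Gamma=Sp(n,\Z)$. If $g$ has
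lower blocks $C,D$, then $j(g,Z)=\det(CZ+D)$. For $X,S\in\mathcal S$ and $B\in GL(n,\R)$ let
$$
\nn(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad
\mm(B)=\begin{pmatrix}B&0\\0&B^{-\top}\end{pmatrix},\qquad
\nb(S)=\begin{pmatrix}1&0\\S&1\end{pmatrix}.
$$
An element of $G$ with invertible lower right block is uniquely of the form $\nn(X)\mm(B)\nb(S)$.
In these coordinates the Haar measure is $|\det B|^{-n-1}dX\,dB\,dS$, where $dB$ is a Haar measure on
$GL(n,\R)$. Suppose that $\gamma\in G$ has lower blocks $C,D$ and that $J=CX+D$ is invertible. Then $J^{-1}C$ is
symmetric and
\begin{equation}\label{bruhat}
\gamma\,\nn(X)\mm(B)\nb(S)=\nn(\gamma X)\,\mm(J^{-\top}B)\,\nb(S+B^\top J^{-1}CB).
\end{equation}

We lift $F$ to the function
$$
\Phi(g)=j(g,i)^{-k}F(gi)
$$
on $\Gamma\backslash G$. It is bounded; equivalently, $(\det\Im Z)^{k/2}F(Z)$ is bounded. It also decays
rapidly: if $\lambda(g)$ is the length of a shortest nonzero vector of $\Z^{2n}g$, then
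\begin{equation}\label{decay}
\Phi(g)\ll_N\lambda(g)^N\qquad\text{for every }N\geqslant0.
\end{equation}
Modular forms of weight less than $n/2$ are singular [Fr], so $k\geqslant n/2$.

\begin{lemma}\label{fourier}
Uniformly for $Y\in\mathcal P$,
\begin{equation}\label{pars}
(\det Y)^k\sum_Q|a(Q)|^2e^{-\tr QY}\ll1,\qquad
\sum_Qe^{-\tr QY}\ll(\det Y)^{-\frac{n+1}2},
\end{equation}
and hence
\begin{equation}\label{abs}
(\det Y)^{\frac k2}\sum_Q|a(Q)|e^{-\tr QY}\ll(\det Y)^{-\frac{n+1}4}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The first bound is Parseval's identity for $F(X+iY/4\pi)$. For the second we may
take $Y$ Minkowski reduced, so that $\tr QY\gg\sum Q_{ii}Y_{ii}$. There are
$O(\prod Q_{ii}^{(n-1)/2})$ matrices $Q$ with a given diagonal. Thus the sum is
$O(\prod Y_{ii}^{-(n+1)/2})$, and $\prod Y_{ii}\geqslant\det Y$. Cauchy's inequality gives \eqref{abs}. $\Box$

\begin{lemma}\label{matrix}
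Let $\mu_k$ be the probability measure on $\mathcal P$ with density proportional to
$e^{-2\tr\Xi}(\det\Xi)^{k-(n+1)/2}$. For $U\in\mathcal S$,
$$
\int_{\Gamma\backslash G}\Phi(g\,\nn(U))\overline{\Phi(g)}\,dg=\|\Phi\|_2^2\int_{\mathcal P}e^{i\tr\Xi U}d\mu_k(\Xi).
$$
\end{lemma}

\noindent{\bf Proof.} The function $M(Z)=\int_{\Gamma\backslash G}(F|_kg)(Z)\overline{\Phi(g)}\,dg$ is holomorphic on
$\mathbb H_n$. It satisfies $M|_k\kappa=j(\kappa,i)^{-k}M$ for all $\kappa$ in the stabilizer of $i$, and
so does $\det(Z+i)^{-k}$. In the bounded model of $\mathbb H_n$ their quotient is holomorphic and
invariant under scalar rotations, so it is constant. The left side of the lemma is therefore
$M(U+i)=\|\Phi\|_2^2\det(1-iU/2)^{-k}$. Siegel's gamma integral, which converges as $k>(n-1)/2$,
identifies this with the right side. $\Box$

\medskip
We cover $\mathcal H=GL(n,\Z)\backslash GL(n,\R)$ by a Siegel set $\mathfrak S$. Its elements are
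$h=ua\kappa$, where $u$ is a bounded upper triangular unipotent matrix, $\kappa\in O(n)$, and
$a=\operatorname{diag}(a_1,\dots,a_n)$ is positive with $a_i\gg a_{i+1}$. Put
$$
\delta=\delta(h)=\prod_{i<j}\frac{a_i}{a_j},\qquad
\Delta=\Delta(h)=\max\left(|\det h|,|\det h|^{-1}\right)^{\frac{n+1}2}.
$$
Then $dh=\delta^{-1}du\,d^\times a\,d\kappa$. Let $\Gamma_h=\mm(h)^{-1}\Gamma\,\mm(h)$.

\begin{lemma}\label{inj}
Let $\mathcal C\subset G$ be a fixed compact set. For $h\in\mathfrak S$,
$$
\#(\Gamma_h\cap\mathcal C)\ll\Delta^2\delta^3.
$$
\end{lemma}

\noindent{\bf Proof.} Since $a^{-1}h$ is bounded, we may take $h=a$. Conjugating by a Weyl element
of $\Gamma$ replaces $\mm(a)$ by an element $b$ of the positive Weyl chamber of $G$. Let $N$ be
the maximal unipotent subgroup. If $\gamma b\in b\,\mathcal C$, then $\nu\gamma b$ lies in a fixed Siegel set
of $G$ for some $\nu\in N(\Z)$. By the Siegel property [Bo], $\gamma$ lies in one of finitely many
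fixed cosets $N(\Z)\gamma_0$. Two such $\gamma$ in the same coset differ by an element $\nu\in N(\Z)$
for which $b^{-1}\nu b$ is bounded. The count is thus $O(\prod_{\alpha>0}\alpha(b))$, where $\alpha$ runs over
the positive roots. With $x_i=\log a_i$, this product equals
$$
\exp\Big(\sum_{i<j}|x_i-x_j|+\sum_{i\leqslant j}|x_i+x_j|\Big).
$$
The first sum is $\log\delta+O(1)$. So it suffices to show that
$$
\sum_{i\leqslant j}|x_i+x_j|\leqslant(n+1)\Big|\sum_ix_i\Big|+2\sum_{i<j}|x_i-x_j|.
$$
By the triangle inequality and symmetry, we may assume that $\sum x_i=0$ and $x_1\geqslant\dots\geqslant x_n$.
On this cone the left side is convex and the right side is linear. An extreme ray is spanned by a vector with $p$ entries
$q$ and $q$ entries $-p$, where $p+q=n$ and $p,q\geqslant1$. There the inequality reads
$pq(n+2+|p-q|)\leqslant2npq$, which is true. $\Box$

\section{Koecher--Maass series}

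Integrate the two bounds \eqref{pars} over the $GL(n,\Z)$-classes of $Y$ with $\det Y=1/X$. This
space has finite volume, and unfolding gives
\begin{equation}\label{classes}
\sum_{\{Q\},\ \det Q\asymp X}\frac{|a(Q)|^2}{w(Q)(\det Q)^k}\ll1,\qquad
\sum_{\{Q\},\ \det Q\asymp X}\frac1{w(Q)}\ll X^{\frac{n+1}2}.
\end{equation}
Hence $K_F(s)$ converges absolutely for $\Re s>\frac k2+\frac{n+1}4$.

For $h\in\mathfrak S$ we have $\lambda(\mm(h))\leqslant\min(a_n,a_1^{-1})$. So by \eqref{decay} the integral
$$
\Lambda(s,Z)=\int_{\mathcal H}F(hZh^\top)|\det h|^{2s}dh
$$
converges absolutely and locally uniformly for $s\in\mathbb C$ and $Z\in\mathbb H_n$. We put
$\Lambda(s)=\Lambda(s,i)$. By the theorem of Koecher and Maass (see [Ma], \S15),
$$
\Lambda(s)=c\,(2\pi)^{-ns}\prod_{l=0}^{n-1}\Gamma\left(s-\tfrac l2\right)K_F(s),\qquad
\Lambda(s)=i^{nk}\Lambda(k-s).
$$
Stirling's formula now gives \eqref{convex}. It also shows that for $s=\frac k2+it$ and $|t|\geqslant1$,
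\begin{equation}\label{stirling}
|\Lambda(s)|\asymp e^{-\frac{\pi n|t|}2}|t|^{\frac{nk-d}2}|K_F(s)|.
\end{equation}

\begin{lemma}\label{period}
Take the branch of $\log\det(Z/i)$ which is real on $i\mathcal P$. Then
$$
\Lambda(s,Z)=\det(Z/i)^{-s}\Lambda(s).
$$
In particular, for $s=\frac k2+it$ and $g\in G$,
\begin{equation}\label{per}
\int_{\mathcal H}\Phi(\mm(h)g)|\det h|^{2it}dh=\ell(g)\Lambda(s),\qquad
\ell(g)=j(g,i)^{-k}\det(gi/i)^{-s}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} For $Z=iY$ substitute $h\to hY^{-1/2}$. Both sides are holomorphic in $Z$, so the
first identity holds on $\mathbb H_n$. The second follows from
$\Phi(\mm(h)g)=(\det h)^kj(g,i)^{-k}F(h(gi)h^\top)$. $\Box$

\medskip
The cusp form $\overline{F(-\bar Z)}$ has Fourier coefficients $\overline{a(Q)}$. So in both theorems it is enough
to treat negative $t$ of large absolute value.

\section{Evaluation of the local factor}

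In Sections 4--6, $T$ is large and
$$
s=\frac k2-iT,\qquad L=T^{\frac15},\qquad R=T^{\frac25}.
$$
Thus $LR^2=T$ and $R=L^2$. Let $0<\eta<1$ be a small constant. We consider the elements
\begin{equation}\label{test}
g=p\,q(U),\qquad p=\nn(1)\mm(A)\nb(S),\qquad q(U)=\mm(T^{-\frac12})\nn(U),
\end{equation}
where
$$
\|A-1\|\leqslant\eta/R,\qquad\|S\|\leqslant\eta L,\qquad\|U\|\leqslant R.
$$

\begin{lemma}\label{local}
For $g$ as in \eqref{test}, we have $gi=1+O(R/T)$, all eigenvalues of $\Im(gi)$ are $\asymp1/T$, and
$|j(g,i)|\asymp T^{n/2}$. Moreover,
$$
\ell(g)=e^{\frac{i\pi ns}2-n}\,T^{-\frac{nk}2}\,e^{i\tr U}\left(1+O(\eta+T^{-\frac15})\right),
$$
with an implied constant independent of $\eta$.
\end{lemma}

\noindent{\bf Proof.} Put $W=(U+i)/T$. Then $\|W\|\leqslant2R/T$ and $\|SW\|\leqslant2\eta/R$, so
$$
gi=1+AW(1+SW)^{-1}A^\top=1+W+O(\eta/T).
$$
The lower blocks of $g$ satisfy $Ci+D=T^{1/2}A^{-\top}(1+SW)=T^{1/2}(1+O(1/R))$. Since
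$\Im(gi)=(Ci+D)^{-\top}\overline{(Ci+D)}{}^{-1}$, this proves the first assertions. It also gives
$j(g,i)^{-k}=T^{-nk/2}(1+O(1/R))$. Finally,
$$
\log\det(gi/i)=-\frac{i\pi n}2+\frac{\tr U+in}T+O\left(\frac\eta T+\frac{R^2}{T^2}\right).
$$
Multiplying by $-s$ and exponentiating completes the proof. $\Box$

\medskip
Fix a smooth function $\beta\geqslant0$ on $\mathcal S$, of integral $1$ and supported in $\|U\|\leqslant1$. Define
$$
\Phi_1(g)=R^{-d}\int_{\mathcal S}\beta(U/R)\,e^{-i\tr U}\,\Phi(g\,q(U))\,dU.
$$
By Lemma \ref{matrix} and the rapid decay of the Fourier transform of $\beta$,
\begin{equation}\label{norm}
\|\Phi_1\|_2^2\ll\int_{\mathcal P}\left(1+R\|\Xi-1\|\right)^{-2d}d\mu_k(\Xi)\ll R^{-d},
\end{equation}
because the density of $\mu_k$ is bounded near $\Xi=1$.

Let $dp$ be the probability measure on the elements $p$ in \eqref{test} which is proportional to
$dA\,dS$. Fix a smooth compactly supported function $\omega\geqslant0$ on $GL(n,\R)$ of integral $1$, and put
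\begin{equation}\label{Ih}
I(h)=\iint\omega(h_1)|\det h_1|^{-2iT}\,\Phi_1(\mm(hh_1)p)\,dh_1\,dp.
\end{equation}
By right invariance of $dh$, formula \eqref{per} and Lemma \ref{local},
$$
\int_{\mathcal H}I(h)|\det h|^{-2iT}dh
=e^{\frac{i\pi ns}2-n}\,T^{-\frac{nk}2}\Lambda(s)\left(1+O(\eta+T^{-\frac15})\right).
$$
We now fix $\eta$ so small that the error term is at most $\frac12$ for large $T$. Then \eqref{stirling} yields
\begin{equation}\label{reduce}
K_F(s)\ll T^{\frac d2}\int_{\mathfrak S}|I(h)|\,dh.
\end{equation}
We shall use two bounds for $I(h)$. The first comes from the Fourier expansion.

\begin{lemma}\label{first}
For all $h\in GL(n,\R)$ we have $I(h)\ll\Delta^{-1}$.
\end{lemma}

\noindent{\bf Proof.} It is enough to prove this for
$$
I_g(h)=\int\omega(h_1)|\det h_1|^{-2iT}\Phi(\mm(hh_1)g)\,dh_1,
$$
uniformly for $g$ as in \eqref{test}. Write $gi=X_0+iY_0$ and $Q_h=h^\top Qh$. Then
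$$
I_g(h)=\frac{(\det h)^k}{j(g,i)^k}\sum_Qa(Q)\int\omega(h_1)|\det h_1|^{2s}\,
e\big(\tr Q_hh_1(X_0+iY_0)h_1^\top\big)\,dh_1.
$$
Substitute $h_1X_0^{1/2}=X^{1/2}\kappa$ with $X\in\mathcal P$ and $\kappa\in O(n)$. For fixed $\kappa$, the integral over $X$
has the phase
$$
2\pi\tr Q_hX-T\log\det X.
$$
Its amplitude is supported in a fixed compact subset of $\mathcal P$. Since $Y_0\asymp1/T$, the amplitude and each of its derivatives are
$O(e^{-c\tr Q_h/T})$. The graph of $\log\det X$ has nonvanishing Gaussian curvature. By stationary
phase ([St], Chapter VIII, \S3) the integral is $O(T^{-d/2}e^{-c\tr Q_h/T})$, uniformly in the linear part of the
phase. Now \eqref{abs} with $Y=c\,hh^\top/T$ gives
$$
I_g(h)\ll T^{-\frac d2}\left(T^{-n}|\det h|^2\right)^{-\frac{n+1}4}=|\det h|^{-\frac{n+1}2}.
$$

Next let $w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\Gamma$. We have
$\Phi(\mm(h)g)=\Phi(\mm(h^{-\top})w_0g)$. The point $w_0gi=-(gi)^{-1}$ has real part $-1+O(R/T)$ and
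imaginary part $\asymp1/T$, and $|j(w_0g,i)|\asymp T^{n/2}$. After the substitution $h_1\to h_1^{-\top}$ the same
argument applies, up to signs in the phase. It gives $I_g(h)\ll|\det h|^{(n+1)/2}$. $\Box$

\section{Sums over the modular group}

Fix a compact set $\Omega\subset\mathcal P$ and a constant $c_0\geqslant1$. For $\gamma\in G$ with lower blocks $C,D$ and for
$X\in\mathcal S$, we write $J=CX+D$. When $J$ is invertible we put
$$
\Psi_\gamma(X)=J^\top(\gamma X)J-X.
$$
Let $E_\gamma$ be the set of $X\in\Omega$ such that $J$ is invertible and
\begin{equation}\label{Egamma}
\gamma X\in\Omega,\qquad\|J^{\pm1}\|\leqslant c_0,\qquad\|C\|\leqslant c_0L,\qquad\|\Psi_\gamma(X)\|\leqslant c_0/R.
\end{equation}
The aim of this section is the following estimate.

\begin{proposition}\label{count}
For $h\in\mathfrak S$,
$$
\sum_{\gamma\in\Gamma_h}|E_\gamma|\ll\Delta^2\delta^3.
$$
\end{proposition}

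We sort the elements $\gamma$ by the approximate rank of $C$. Let $\sigma_1\geqslant\dots\geqslant\sigma_n$ be the singular values of $C$, and put
$\sigma_{n+1}=0$. Let $c_1$ be a constant which is large in terms of $c_0$ and $\Omega$. The \emph{type} of $\gamma$ is the least
$r\in\{0,\dots,n\}$ with $\sigma_{r+1}\leqslant c_1^{n-r}$. Thus
\begin{equation}\label{gap}
\sigma_{r+1}\ll1,\qquad\text{and}\qquad\sigma_r>c_1\max(1,\sigma_{r+1})\quad\text{if }r\geqslant1.
\end{equation}
The symmetric matrices of rank at most $r$ form a variety of dimension
$$
d_r=r(n-r)+\frac{r(r+1)}2.
$$

\begin{lemma}\label{sublevel}
Suppose that $\gamma$ has type $r$ and that $E_\gamma$ is not empty. Then there is a measurable set $E_\gamma^*\subset\mathcal S$, on which
$X$, $\gamma X$, $J$ and $J^{-1}$ are $O(1)$, such that
$$
|E_\gamma|\ll R^{-\frac{d_r}2}|E_\gamma^*|.
$$
\end{lemma}

\noindent{\bf Proof.} Give $\mathcal S$ the norm $\|U\|_\gamma=\|U\|+\|CU\|$, and let $\mathcal B$ be its unit ball.
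By \eqref{Egamma}, the set $E_\gamma$ has bounded diameter in this norm. So for a fixed $\eta_1>0$ it is covered by
$O(1)$ balls $X_0+\eta_1\mathcal B$ with $X_0\in E_\gamma$. We study one such ball.

Put $J_0=CX_0+D$, $S_0=J_0^{-1}C$ and $P=J_0^\top(\gamma X_0)J_0$. For $X=X_0+U$, formula \eqref{bruhat} gives
$$
J=J_0(1+S_0U),\qquad\gamma X=\gamma X_0+J_0^{-\top}U(1+S_0U)^{-1}J_0^{-1}.
$$
If $\eta_1$ is small, it follows that $X$, $\gamma X$ and $J^{\pm1}$ are bounded on the ball. We take any one of the balls
as $E_\gamma^*$, so that $|E_\gamma^*|\asymp|\mathcal B|$. The same formulas give the exact expansion
\begin{equation}\label{taylor}
\Psi_\gamma(X_0+U)-\Psi_\gamma(X_0)=US_0P+PS_0U+U(S_0PS_0+S_0)U.
\end{equation}

The matrix $P$ lies in a fixed compact subset of $\mathcal P$. Write $P=P_0P_0^\top$ in such a way that
$$
P_0^\top S_0P_0=\Sigma=\operatorname{diag}(s_1,\dots,s_n),\qquad|s_1|\geqslant\dots\geqslant|s_n|.
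$$
Then $|s_i|\asymp\sigma_i$, with constants independent of $c_1$. By \eqref{gap} we may assume that
\begin{equation}\label{gap2}
|s_i|\geqslant1\quad(i\leqslant r),\qquad|s_j|\leqslant\tfrac12|s_i|\quad(i\leqslant r<j).
\end{equation}
Write $U=P_0U'P_0^\top$, and use the coordinates
$$
u_{ij}=\max(1,|s_i|)\,U'_{ij}\qquad(i\leqslant j).
$$
We have $\|U\|_\gamma\asymp\|U'\|+\|\Sigma U'\|\asymp\max|u_{ij}|$. Multiply \eqref{taylor} by $P_0^{-1}$ on the left and by
$P_0^{-\top}$ on the right. The result is $U'\Sigma+\Sigma U'+U'(\Sigma^2+\Sigma)U'$, and for $i\leqslant j$ its $(i,j)$ entry is
\begin{equation}\label{entry}
\frac{s_i+s_j}{\max(1,|s_i|)}\,u_{ij}+q_{ij}(u).
\end{equation}
Here $q_{ij}$ is a quadratic form with bounded coefficients, since the entries of $U'$ and of $\Sigma U'$ are
linear forms in $u$ with bounded coefficients.

Let $V$ be the set of pairs $i\leqslant j$ with $i\leqslant r$ for which $j>r$ or $s_is_j>0$. By \eqref{gap2}, for $(i,j)\in V$ the
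coefficient of $u_{ij}$ in \eqref{entry} is at least $\frac12$ in absolute value. If $\eta_1$ is small, each $q_{ij}$ has
Lipschitz constant at most $\frac14$ on $\eta_1\mathcal B$ with respect to the maximum norm in $u$. Consider two points of
$E_\gamma$ in our ball which have the same coordinates outside $V$. The values of \eqref{entry} at these points differ by
$O(1/R)$, so their coordinates in $V$ differ by $O(1/R)$ as well. Fubini's theorem gives
$$
|E_\gamma\cap(X_0+\eta_1\mathcal B)|\ll R^{-\#V}|\mathcal B|.
$$
Finally, suppose that $r_+$ of the numbers $s_1,\dots,s_r$ are positive and $r_-$ are negative. Then
$$
\#V=r(n-r)+\frac{r_+(r_++1)}2+\frac{r_-(r_-+1)}2\geqslant r(n-r)+\frac{r(r+1)}4\geqslant\frac{d_r}2.
$$
This proves the lemma. $\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{count}.} Fix $r$ and $X$. We count the $\gamma\in\Gamma_h$ of type $r$ for which
$E_\gamma$ is not empty and $X\in E_\gamma^*$. For each of them the symmetric matrix $S_\gamma=J^{-1}C$ has norm $O(L)$.
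By \eqref{gap} it is within $O(1)$ of a symmetric matrix of rank at most $r$.

The symmetric matrices of rank at most $r$ and norm at most $1$ form a Lipschitz image of a compact part of a
$d_r$-dimensional manifold, namely the bundle of quadratic forms over the Grassmannian of $r$-planes.
Hence the matrices $S_\gamma$ lie in $O(L^{d_r})$ balls of radius $1$. If $S_{\gamma_1}$ and $S_{\gamma_2}$ lie in the same
ball, then by \eqref{bruhat}
$$
\gamma_1\gamma_2^{-1}=\nn(\gamma_1X)\,\mm(J_1^{-\top})\,\nb(S_{\gamma_1}-S_{\gamma_2})\,\mm(J_2^{\top})\,\nn(-\gamma_2X)
$$
lies in a fixed compact set. By Lemma \ref{inj}, the number of our $\gamma$ is $O(L^{d_r}\Delta^2\delta^3)$.
We integrate over $X$, which is confined to a bounded set, and apply Lemma \ref{sublevel}:
$$
\sum_{\gamma\in\Gamma_h}|E_\gamma|\ll\Delta^2\delta^3\sum_{r=0}^nL^{d_r}R^{-\frac{d_r}2}.
$$
Since $R=L^2$, the proposition follows. $\Box$

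\section{The bound in arbitrary degree}

We can now prove the second bound for $I(h)$.

\begin{lemma}\label{second}
For $h\in\mathfrak S$ we have $I(h)\ll T^{-\frac d{10}}\Delta\,\delta^{\frac32}$.
\end{lemma}

\noindent{\bf Proof.} In \eqref{Ih} we have
$$
\mm(h_1)p=\nn(X)\mm(B)\nb(S),\qquad X=h_1h_1^\top,\quad B=h_1A.
$$
For a suitable fixed compact set $\Omega\subset\mathcal P$ and a suitable constant $c_2$, this element lies in
$$
\mathcal E=\left\{\nn(X)\mm(B)\nb(S):\ X\in\Omega,\ \|BB^\top-X\|\leqslant c_2/R,\ \|S\|\leqslant L\right\}.
$$
On $\mathcal E$ the matrices $B^{\pm1}$ are bounded. Change variables from $h_1$ to $B$. For fixed $B$, the map
$A\mapsto X=B(A^\top A)^{-1}B^\top$ is a submersion near $A=1$. It carries the normalized measure on
$\|A-1\|\leqslant\eta/R$ to a measure of density $O(R^d)$. Therefore
$$
I(h)\ll R^dL^{-d}\int_{\mathcal E}|\Phi_1(\mm(h)g)|\,dg.
$$
We fold this integral onto $\Gamma\backslash G$ and apply Cauchy's inequality and \eqref{norm}. This gives
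\begin{equation}\label{CS}
|I(h)|^2\ll R^{d}L^{-2d}\sum_{\gamma\in\Gamma_h}\vol\left(\mathcal E\cap\gamma^{-1}\mathcal E\right).
\end{equation}

Suppose that $g=\nn(X)\mm(B)\nb(S)$ and $\gamma g$ both lie in $\mathcal E$. The lower right block of $\gamma g$ is
$JB^{-\top}$, so $J$ is invertible. From \eqref{bruhat} we read off that $\gamma X\in\Omega$, that $J^{\pm1}\ll1$, that
$C\ll L$, and that
$$
J^{-\top}BB^\top J^{-1}=\gamma X+O(1/R).
$$
As $BB^\top=X+O(1/R)$, this means that $X\in E_\gamma$ for a suitable fixed $c_0$. For a given $X$, the
pairs $(B,S)$ allowed in $\mathcal E$ have measure $O(R^{-d}L^d)$. So \eqref{CS} and Proposition \ref{count} give
$$
|I(h)|^2\ll L^{-d}\sum_{\gamma\in\Gamma_h}|E_\gamma|\ll T^{-\frac d5}\Delta^2\delta^3.\qquad\Box
$$

\medskip
Insert Lemmas \ref{first} and \ref{second} into \eqref{reduce}. We integrate first over the scalar matrices, which
do not change $\delta$, and use
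$$
\int_1^\infty\min\left(\Delta^{-1},T^{-\frac d{10}}\Delta\,\delta^{\frac32}\right)\frac{d\Delta}\Delta\ll T^{-\frac d{20}}\delta^{\frac34}.
$$
What remains is the integral of $\delta^{-1/4}$ over the ratios $a_i/a_{i+1}\gg1$ with multiplicative Haar measure, and this converges. Hence
$$
K_F\left(\tfrac k2-iT\right)\ll T^{\frac d2-\frac d{20}}=T^{\frac{9n(n+1)}{40}},
$$
and Theorem \ref{T1} is proved. $\Box$

\section{Degree two: Part I}

In the last two sections $n=2$. Write the Fourier--Jacobi expansion of $F$ together with its theta decomposition as
\begin{equation}\label{FJ}
F\begin{pmatrix}\tau&\zeta\\\zeta&\tau'\end{pmatrix}
=\sum_{m\geqslant1}e(m\tau')\sum_{r\in\Z}h_{m,r}(\tau)\,e\left(\frac{r^2\tau}{4m}+r\zeta\right),
\end{equation}
where $h_{m,r}$ depends only on $r$ modulo $2m$. By [EZ], \S5,
\begin{equation}\label{weil}
\begin{split}
h_{m,\mu}(\tau+1)&=e\left(-\frac{\mu^2}{4m}\right)h_{m,\mu}(\tau),\\
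h_{m,\mu}(-1/\tau)&=\frac{\tau^k}{\sqrt{2m\tau/i}}\sum_{\nu\ (\mathrm{mod}\ 2m)}e\left(\frac{\mu\nu}{2m}\right)h_{m,\nu}(\tau).
\end{split}
\end{equation}
Put
$$
H_{m,\mu}(\tau)=(\Im\tau)^{\frac k2-\frac14}|h_{m,\mu}(\tau)|.
$$
By \eqref{weil}, the sum $\sum_\mu H_{m,\mu}^2$ is invariant under $SL(2,\Z)$. The function $H_{m,0}$ is invariant under
$\Gamma_0(4m)$, because in the Weil representation this group acts on the zero component by roots of unity
([Sh], Proposition 1.6). Let $d\mathsf a$ be the hyperbolic area, and define
$$
P_m=\int_{SL(2,\Z)\backslash\mathbb H_1}\ \sum_{\mu\ (\mathrm{mod}\ 2m)}H_{m,\mu}^2\,d\mathsf a.
$$
The next bound is a weak form of a theorem of Kohnen and Skoruppa [KS]. We include a direct proof.

\begin{lemma}\label{KS}
For $M>0$ we have $\sum_{m\leqslant M}P_m\ll M^{k+\frac12}$.
\end{lemma}

\noindent{\bf Proof.} Fix $\tau$, and take $\Im\zeta=x\,\Im\tau$ and $\Im\tau'=y+x^2\Im\tau$. Then $\det\Im Z=y\,\Im\tau$.
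Integrate the bound $(\det\Im Z)^k|F(Z)|^2\ll1$ over $\Re\tau'$, $\Re\zeta$ and $x$ in $[0,1]$. By \eqref{FJ} we get
$$
y^k\sum_m(4m)^{-\frac12}e^{-4\pi my}\sum_\mu H_{m,\mu}(\tau)^2\ll1.
$$
Now take $y=1/M$ and integrate over $\tau$. $\Box$

\medskip
Let $f(m)^2$ be the largest square dividing $m$. For $M\geqslant1$,
\begin{equation}\label{fm}
\sum_{m\leqslant M}f(m)\leqslant\sum_{f\leqslant\sqrt M}f\cdot\frac M{f^2}\ll M\log2M.
\end{equation}

\begin{lemma}\label{frame}
We have
$$
\int_{\Gamma_0(4m)\backslash\mathbb H_1}H_{m,0}^2\,d\mathsf a\ll m^\varepsilon f(m)P_m.
$$
\end{lemma}

\noindent{\bf Proof.} By \eqref{weil} and the orthogonality of additive characters,
$$
\sum_{l\ (\mathrm{mod}\ 4m)}H_{m,0}\left(\frac{-1}{\tau+l}\right)^2
=2(\Im\tau)^{k-\frac12}\sum_{b\ (\mathrm{mod}\ 4m)}\Bigg|\sum_{\substack{\mu\ (\mathrm{mod}\ 2m)\\\mu^2\equiv b\ (\mathrm{mod}\ 4m)}}h_{m,\mu}(\tau)\Bigg|^2.
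$$
The inner sum has $O(m^\varepsilon f(m))$ terms. So the right side is
$$
O\Big(m^\varepsilon f(m)\sum_\mu H_{m,\mu}(\tau)^2\Big).
$$
Replace $\tau$ by $\gamma\tau$ and average over $\gamma\in\Gamma(4m)\backslash SL(2,\Z)$. The last bound does not change. Each of the
$4m$ terms on the left becomes the average of $H_{m,0}(\gamma\tau)^2$ over $\Gamma_0(4m)\backslash SL(2,\Z)$. There are
$O(m^{1+\varepsilon})$ such cosets. Integrating over $\tau$ gives the lemma. $\Box$

\begin{lemma}\label{ray}
Let $T$ be large, $|z|=1$, $\Im z\asymp1/T$ and $Y_1>0$. Then
$$
A_m^2:=\int_{y\asymp Y_1}H_{m,0}\left(\frac{-1}{zy}\right)^2\frac{dy}y
\ll\frac1T\left(1+\frac1{Y_1}\right)\left(1+\frac{TY_1}m\right)m^\varepsilon f(m)P_m.
$$
\end{lemma}

\noindent{\bf Proof.} Since $h_{m,0}$ is holomorphic, $H_{m,0}(\tau)^2$ is bounded by a constant times the integral of
$H_{m,0}^2$ over the hyperbolic unit disc about $\tau$. The point $-1/(zy)$ has absolute value $1/y$ and height
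$\asymp1/(Ty)$. Thus the set of $y$ for which it lies in a given unit disc has measure $O(1/T)$ with respect to $dy/y$. It follows that
$$
A_m^2\ll\frac1T\int_{\mathcal R}H_{m,0}^2\,d\mathsf a,\qquad
\mathcal R=\left\{\tau:\ |\Re\tau|\ll\frac1{Y_1},\ \Im\tau\gg\frac1{TY_1}\right\}.
$$
For any $\tau$ and $V>0$, the number of $\gamma\in\Gamma_\infty\backslash\Gamma_0(q)$ with $\Im\gamma\tau>1/V$ is at most $1+10V/q$
([Iw], Lemma 2.10). Hence $\mathcal R$ covers $\Gamma_0(4m)\backslash\mathbb H_1$ with multiplicity
$O((1+1/Y_1)(1+TY_1/m))$. Now apply Lemma \ref{frame}. $\Box$

\section{Degree two: Part II}

Let $T$ be large, and let $d^*Y=(\det Y)^{-3/2}dY$ be the invariant measure on $\mathcal P$. Apply Lemma \ref{period} to
the scalar matrix $z=e^{i/T}$. For $s=\frac k2+it$ with $-2T\leqslant t\leqslant-T$, we obtain from \eqref{stirling}
\begin{equation}\label{rot}
|K_F(s)|\asymp T^{\frac32-k}\left|\int_{GL(2,\Z)\backslash\mathcal P}F(zY)(\det Y)^sd^*Y\right|.
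\end{equation}
Fix a smooth function $\chi$ on $(0,\infty)$ which vanishes on $(0,\frac12]$ and satisfies $\chi(y)+\chi(1/y)=1$. Split the
integral with $y=\det Y$. In the part containing $\chi(1/y)$, substitute $Y\to Y^{-1}$ and use
$F(-Z^{-1})=(\det Z)^kF(Z)$. Up to a factor of absolute value $1$, it becomes the part containing $\chi(y)$ with $(z,t)$ replaced by $(-\bar z,-t)$.

So let $|z|=1$ and $\Im z\asymp1/T$, and put
$$
\mathcal J(t)=T^{-k}\int_{GL(2,\Z)\backslash\mathcal P}\chi(\det Y)F(zY)(\det Y)^{\frac k2+it}d^*Y.
$$
Write $\|\cdot\|_*$ for the sum of the supremum norm and the $L^2$ norm on $T\leqslant|t|\leqslant2T$. By \eqref{rot}, both
assertions of Theorem \ref{T2} follow from the next proposition.

\begin{proposition}\label{Jbound}
We have $\|\mathcal J\|_*\ll T^{-\frac12+\varepsilon}$.
\end{proposition}

\noindent{\bf Proof.} For a binary form $Y_0$ of determinant $1$, Poisson summation shows that
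$\vartheta(u)=\sum_{\mathbf v\in\Z^2}e^{-\pi u\,\mathbf v^\top Y_0\mathbf v}$ satisfies $\vartheta(u)=u^{-1}\vartheta(1/u)$.
Differentiating at $u=1$ gives
\begin{equation}\label{one}
\sum_{\mathbf v\neq0}\psi_0(\mathbf v^\top Y_0\mathbf v)=1,\qquad\psi_0(u)=(2\pi u-1)e^{-\pi u}.
\end{equation}
We use the coordinates
$$
Y=\begin{pmatrix}y_1&y_1x\\y_1x&y_2+y_1x^2\end{pmatrix},\qquad v=\sqrt{\frac{y_2}{y_1}},\qquad
d^*Y=\frac1v\,dx\,\frac{dy_1}{y_1}\frac{dy_2}{y_2}.
$$
Insert \eqref{one} with $Y_0=Y/\sqrt{\det Y}$ into $\mathcal J(t)$ and unfold, as we may by \eqref{decay}. This gives
$$
\mathcal J(t)=c\,T^{-k}\int_0^\infty\!\!\int_0^\infty\chi(y_1y_2)\psi(v)(y_1y_2)^{\frac k2+it}\int_0^1F(zY)\,dx\,\frac{dy_1}{y_1}\frac{dy_2}{y_2},
$$
where $\psi(v)=v^{-1}\sum_{l\geqslant1}\psi_0(l^2/v)$. For every $j\geqslant0$,
$$
v^j\psi^{(j)}(v)\ll_j\rho(v):=\min\left(v^{-\frac12},v^2\right).
$$

Put $\tau=zy_1$. At $Z=zY$, the term $(m,r)$ of \eqref{FJ} is
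$$
e(mzy_2)\,h_{m,r}(\tau)\,e\left(m\tau\left(x+\frac r{2m}\right)^2\right).
$$
Summing over $r$ in a class modulo $2m$ and integrating over $0\leqslant x\leqslant1$ produces a complete Gaussian integral. By \eqref{weil},
\begin{equation}\label{key}
\int_0^1F(zY)\,dx=\sum_m\frac{e(mzy_2)}{\sqrt{2m\tau/i}}\sum_\mu h_{m,\mu}(\tau)
=\tau^{-k}\sum_me(mzy_2)\,h_{m,0}(-1/\tau).
\end{equation}

We decompose $\mathcal J$ smoothly into pieces $\mathcal J_{Y_1,Y_2}$ on which $y_1\asymp Y_1$ and $y_2\asymp Y_2$, with $Y_1,Y_2$
powers of $2$. Because of $\chi$, only pieces with $Y_1Y_2\gg1$ occur. Put
$$
v_0=\sqrt{Y_2/Y_1},\qquad M=T/Y_2.
$$
By Mellin inversion, the smooth weight of a piece has the form
$$
\omega_1(y_1/Y_1)\,\omega_1(y_2/Y_2)\int_{\R^2}\widehat W(\xi)\,y_1^{i\xi_1}y_2^{i\xi_2}\,d\xi,\qquad
\widehat W(\xi)\ll\rho(v_0)(1+|\xi|)^{-4},
$$
with a fixed $\omega_1\in C_c^\infty(0,\infty)$. For fixed $\xi$ and $m$, the integrals over $y_1$ and $y_2$ are now separated.

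By the second derivative test, for $T\leqslant|t|\leqslant2T$,
$$
\int\omega_1(y_2/Y_2)\,y_2^{\frac k2+i(t+\xi_2)}e(mzy_2)\frac{dy_2}{y_2}
\ll Y_2^{\frac k2}\,T^{-\frac12}(1+|\xi_2|)^{\frac12}e^{-cm/M}.
$$
The integral over $y_1$, as a function of $t$, is the Mellin transform of a function of size
$$
O\left(T^{\frac k2}(TY_1)^{-\frac14}H_{m,0}\left(\frac{-1}{zy_1}\right)\right)
$$
supported on $y_1\asymp Y_1$. By Cauchy's inequality and Plancherel's theorem, its norm $\|\cdot\|_*$ is
$O(T^{k/2}(TY_1)^{-1/4}A_m)$. Therefore
\begin{equation}\label{piece}
\|\mathcal J_{Y_1,Y_2}\|_*\ll\rho(v_0)\,T^{-\frac12}M^{-\frac k2}(TY_1)^{-\frac14}\sum_me^{-cm/M}A_m.
\end{equation}

Lemma \ref{KS}, \eqref{fm} and Cauchy's inequality show that, for all $X>0$,
$$
\sum_{m\leqslant X}\big(f(m)P_m\big)^{\frac12}\ll X^{\frac k2+\frac34+\varepsilon}.
$$
We have $TY_1/M=Y_1Y_2\gg1$. So Lemma \ref{ray} and partial summation give
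$$
\sum_me^{-cm/M}A_m\ll T^{-\frac12}\left(1+\frac1{Y_1}\right)^{\frac12}(Y_1Y_2)^{\frac12}M^{\frac k2+\frac34+\varepsilon}.
$$
Also $1/Y_1=v_0/\sqrt{Y_1Y_2}\ll v_0$. Substituting into \eqref{piece}, we arrive at
$$
\|\mathcal J_{Y_1,Y_2}\|_*\ll T^{-\frac12}M^\varepsilon\rho(v_0)\left(\frac{1+v_0}{v_0}\right)^{\frac12}
\ll T^{-\frac12}M^\varepsilon\min\left(v_0^{-\frac12},v_0\right).
$$
Since $Y_2=v_0\sqrt{Y_1Y_2}\gg v_0$, we have $M\ll T/v_0$. Summing the geometric series, first over $M$ and then over
$v_0$, proves the proposition, and with it Theorem \ref{T2}. $\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{C1}.} It suffices to treat the range $X/2<\det Q\leqslant X$ with $X$ large. Put $U=X^{3/4}$.
Replace the sharp cutoff by a smooth weight $\varphi(\det Q/X)$ which differs from it only when $\det Q$ is within $X/U$ of
an endpoint. We may arrange that the Mellin transform satisfies
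$$
\widetilde\varphi(it)\ll(1+|t|)^{-1}(1+|t|/U)^{-1}.
$$
There are $O(X^{1/2+\varepsilon})$ classes of each determinant $\asymp X$, and $4\det Q$ is an integer. By \eqref{classes} and Cauchy's
inequality, the replacement costs $O(X^{3/4+\varepsilon}U^{-1/2})$. The smoothed sum equals
$$
\frac1{2\pi}\int_{-\infty}^\infty\widetilde\varphi(it)\,X^{it}K_F\left(\tfrac k2+it\right)dt,
$$
which is $O(U^{1/2+\varepsilon})$ by the mean square estimate in Theorem \ref{T2}. Both bounds are $O(X^{3/8+\varepsilon})$. $\Box$

\end{document}
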